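\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Leray's existence theorem on the whole plane]
{Leray's existence theorem on the whole plane: \\ stationary and time-periodic Navier--Stokes flows \\ for all forces in the energy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every force in $\dot H^{-1}(\R^2)$ generates a stationary Navier--Stokes flow that vanishes at spatial infinity, and that every time-periodic force in $L^2(0,T;\dot H^{-1}(\R^2))$ generates a time-periodic flow with the same property.
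No smallness, symmetry, compact support or pointwise decay is assumed.
The corresponding statement for the linear Stokes equations is false, even for small smooth forces.
If a non-zero net force is added, we obtain a solution whose velocity at infinity is controlled by the net force.
We also show that every solution in the energy class has a limit at infinity, and satisfies the energy equality if this limit is not zero.
The proofs use no maximum principle. They rest on an endpoint Sobolev estimate for fields that solve the stationary Euler equations up to a square integrable stress.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper deals with the forced incompressible Navier--Stokes equations on the whole plane:
\begin{equation}\label{NS}
\begin{cases}
\partial_t u-\Delta u+(u\cdot\nabla)u+\nabla p=f, \qquad & t\in\R,\ x\in\R^2,\\
\div u=0, & t\in\R,\ x\in\R^2.
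\end{cases}
\end{equation}
The force has period $T>0$ in time. We look for a velocity with the same period that is at rest at infinity or, more generally, tends to a constant vector $u_\infty$. Stationary forces and solutions are included as a special case.
The basic information on such a flow is the formal energy balance
\begin{equation}\label{formal}
\int_0^T\!\!\int_{\R^2}|\nabla u|^2\,dx\,dt=\int_0^T\!\!\int_{\R^2}f\cdot(u-u_\infty)\,dx\,dt .
\end{equation}
In three dimensions, this balance and the Sobolev inequality give a weak solution vanishing at infinity for every force in $L^2(0,T;\dot H^{-1})$. The method goes back to Leray \cite{Ler}; see \cite{Gal-book,Gal-Sil}.
In the plane, a field with finite Dirichlet integral may tend to infinity, and the linear Stokes equations do have such solutions for forces in this class.
Our aim is to show that the nonlinear term removes this defect, so that the existence theorem holds in the plane in the same generality.

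\subsection{Known results and the position of this study}
In dimension $n\geq3$, small time-periodic forces generate small time-periodic solutions in scaling critical spaces \cite{Mar,Koz-Nak,Yam-00,Fuj}.
Fujii \cite{Fuj} showed that this theory breaks down for $n=2$. For $1\leq p\leq2$, he found arbitrarily small periodic forces in $\dot B^{2/p-3}_{p,1}(\R^2)$ that have no small periodic solution in $\dot B^0_{2,1}(\R^2)$; see \cite{Fuj-st} for the stationary problem.
This leaves open whether such forces have periodic solutions in some other class.
Perturbation methods give planar solutions near a non-zero uniform flow \cite{Gal-13,Fuj-Tsu}, under symmetry \cite{Yam-09}, or in a rotating frame \cite{HMN}.

For large stationary forces there are two general results.
Guillod and Wittwer \cite{Gui-Wit} constructed solutions with finite Dirichlet integral for $f\in\dot H^{-1}(\R^2)$, but the behavior of these solutions at infinity remained unknown.
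Guillod, Korobkov and Ren \cite{GKR} treated compactly supported forces. They proved that the limit $u_\infty$ can be prescribed if it is large compared with the force, and that $u_\infty=0$ can be prescribed if the net force is zero.
Their main tools compare the means of the velocity over two concentric circles in terms of the Dirichlet integral; see \cite{Kor-Zhu} for a recent sharpening.
These estimates continue the work of Gilbarg and Weinberger \cite{Gil-Wei}, Amick \cite{Ami}, and Korobkov, Pileckas and Russo \cite{KPR} on the convergence of solutions at infinity.
That theory concerns stationary solutions in a region free of forces, where the vorticity and the Bernoulli function obey maximum principles.
It does not apply to a general force in $\dot H^{-1}$, nor to the time average of a periodic flow, which is driven by a Reynolds stress spread over the whole plane.

We prove an estimate of the same kind that uses neither the viscosity nor a maximum principle. It allows us to treat every force for which \eqref{formal} makes sense. To our knowledge, the results are new already for stationary flows.

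\subsection{Main results}
Let $\T=\R/T\mathbb Z$ carry the normalized measure $dt/T$, and let $\overline h$ be the time average of $h$.
We write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and $\|\cdot\|_\T$ for that of $L^2(\T\times\R^2)$.
Fix a radial function $0\leq\varphi\in C_c^\infty(B_1)$ with integral one. Set
\[
D=\{v\in H^1_\loc(\R^2)^2\ ;\ \nabla v\in L^2\},\qquad D_\sigma=\{v\in D\ ;\ \div v=0\},
\]
and equip $D$ with the norm $\|\nabla v\|+|\int\varphi v|$.
We consider the forces in $L^2(\T;D^*)$. By the Riesz representation theorem, they are the distributions
\begin{equation}\label{force}
f=\div F+c(t)\varphi(x),\qquad F\in L^2(\T\times\R^2)^{2\times2},\quad c\in L^2(\T)^2 .
\end{equation}
The vector $c(t)$ is the net force, and $c=0$ means that $f\in L^2(\T;\dot H^{-1}(\R^2))$. We put
\[
K_0=\|F\|_\T+\|c\|_{L^2(\T)},\qquad
\langle f,u\rangle=\frac1T\int_0^T\!\!\int_{\R^2}(-F:\nabla u+\varphi\,c\cdot u)\,dx\,dt .
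\]

A \emph{$T$-periodic solution} is a divergence free field $u=v+w$ such that
\begin{equation}\label{class}
v=\overline u\in D_\sigma,\qquad w\in C(\T;L^2(\R^2))\cap L^2(\T;H^1(\R^2)),
\end{equation}
and such that \eqref{NS} holds when tested with divergence free fields in $C_c^\infty(\T\times\R^2)$.
For a stationary solution, \eqref{class} only says that the Dirichlet integral is finite.
We say that $u$ \emph{has the limit} $u_\infty\in\R^2$ if
\[
\lim_{|x|\to\infty}\ \sup_{t\in\T}\|u(t)-u_\infty\|_{L^2(B_1(x))}=0 .
\]

\subsubsection{Existence}
Our first theorem is the main result of the paper.

\begin{thm}[Existence for arbitrary forces]\label{thm:1}
Let $T>0$.
\begin{enumerate}
\item For every $f\in L^2(\T;\dot H^{-1}(\R^2))$, the system \eqref{NS} has a $T$-periodic solution with the limit $0$.
\item More generally, for every force \eqref{force} there is a $T$-periodic solution with a limit $u_\infty$ such that
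\[
|u_\infty|^2\leq C_0\,\overline c\cdot u_\infty ,
\]
where $C_0$ is an absolute constant. In particular, $u_\infty=0$ if $\overline c=0$.
\end{enumerate}
If $K_0>0$, these solutions satisfy
\begin{equation}\label{apriori}
\|\nabla u\|_\T+\sup_{x\in\R^2}\|u\|_{L^2(\T\times B_1(x))}\leq C(T)K_0\log(2+K_0+K_0^{-1}).
\end{equation}
If $f$ is independent of time, they can be taken stationary.
\end{thm}

\begin{rem}\label{rem:1}
Three comments on Theorem \ref{thm:1} are in order.
\begin{enumerate}
\item The theorem is false for the Stokes equations. Let
\[
\psi=x_2\log\log(3+|x|^2),\qquad V=(\partial_2\psi,-\partial_1\psi),\qquad f=-\delta\Delta V,\quad \delta\neq0 .
\]
Then $f$ is smooth and lies in $\dot H^{-1}$, because $\nabla V\in L^2$. Every stationary Stokes solution in $D_\sigma$ equals $\delta V$ up to a constant, and $|V(x)|\to\infty$ as $|x|\to\infty$. By contrast, the Navier--Stokes equations with this force have a solution that vanishes at infinity.
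\item For $1\leq p\leq2$, the low frequency part of an element of $\dot B^{2/p-3}_{p,\sigma}(\R^2)\subset\dot B^{-2}_{2,\infty}(\R^2)$ lies in $\dot H^{-1}$. Hence part (1) applies to every periodic force in the critical classes of \cite{Fuj} that also belongs to $L^2(\T;H^{-1})$, whatever its size. This includes the counterexamples of \cite{Fuj} when their free time-dependent part is taken in $L^2(\T;H^{-1})$. Those forces therefore do have periodic solutions vanishing at infinity.
\item If $\overline c\neq0$, we obtain only $|u_\infty|\leq C_0|\overline c|$. We do not decide whether $u_\infty=0$ can always be achieved in that case. We also make no claim of uniqueness or of a decay rate.
\end{enumerate}
\end{rem}

The construction also allows us to aim at a non-zero limit.

\begin{thm}[Prescribed velocity at infinity]\label{thm:2}
For every force \eqref{force} and every $U\in\R^2$, there is a $T$-periodic solution with a limit $u_\infty$ such that
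\begin{equation}\label{defect}
|u_\infty-U|^2\leq C_0\left(\langle f,u-U\rangle-\|\nabla u\|_\T^2\right).
\end{equation}
Moreover, the following statements hold.
\begin{enumerate}
\item Either $u_\infty=0$, or $|u_\infty-U|^2\leq C_0\,\overline c\cdot(u_\infty-U)$.
\item If $c=0$ and $4|U|^2>C_0\|F\|_\T^2$, then $u_\infty=U$.
\end{enumerate}
If $f$ is independent of time, the solution can be taken stationary.
\end{thm}

Thus, when $\overline c=0$, every limit $U$ is attained unless there is a solution that vanishes at infinity and dissipates strictly less energy than it receives.

\subsubsection{Behavior of arbitrary solutions at infinity}
The next theorem does not depend on how the solution is constructed.

\begin{thm}[Convergence and energy equality]\label{thm:3}
Every $T$-periodic solution with a force \eqref{force} has a limit $u_\infty\in\R^2$.
If $u_\infty\neq0$, then
\begin{equation}\label{energy}
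\|\nabla u\|_\T^2=\langle f,u-u_\infty\rangle .
\end{equation}
\end{thm}

\begin{rem}\label{rem:3}
We add two observations on stationary solutions.
\begin{enumerate}
\item Theorem \ref{thm:3} shows that all the solutions constructed in \cite{Gui-Wit} have a limit. If in addition $F\in L^q$ for some $q>2$, the interior $W^{1,q}$ estimate for the Stokes system shows that $u(x)\to u_\infty$ uniformly.
\item Let $u$ be a stationary solution outside a disc, with finite Dirichlet integral, zero flux and a force $\div F$, $F\in L^2$. Cutting off the stream function and the pressure gives a solution on the plane. The error is a compactly supported element of $H^{-1}$, so the new force has the form \eqref{force}. Hence $u$ has a limit. For zero flux, this extends the convergence theorem of \cite{KPR} to all forces in the energy class.
\end{enumerate}
\end{rem}

We now describe the proofs. We split $u$ into its time average $v$ and its oscillation $w$, as is usual for periodic flows \cite{Gal-Kye}. We then regard the viscous stress, the force and the Reynolds stress together as one error $H\in L^2$ in the stationary Euler equations for $v$.

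By Bernoulli's law, the speed along a streamline can change only through the pressure. The pressure is bounded by the Dirichlet integral, by Wente's inequality. Since $H$ is rough, the law cannot be applied to a single streamline, and we test the equation with a stream tube instead. The tube is as wide as the radius at its two ends and relatively thinner in between. With this choice the errors from the intermediate dyadic scales form geometric series, and their sum does not depend on the number of scales. For the direction of $v$ we use a weak form of an identity from \cite{Gil-Wei}.

If the limit is not zero, then after smoothing, the stream function is a global coordinate (the von Mises variable). In this coordinate the Bernoulli function solves a linear equation with constant coefficients. This shows that no energy crosses infinity.

Finally, we construct solutions by adding a small damping. A wrong limit would require a definite amount of energy to be lost in the approximation, and the energy equality rules this out. This way of identifying the limit follows the strategy of \cite{GKR}.

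\subsection{Organization and notation}
Section \ref{sec:pre} collects elementary estimates and identifies the pressure.
Section \ref{sec:vel} contains the velocity estimate.
We prove Theorem \ref{thm:3} in Section \ref{sec:inf}, and Theorems \ref{thm:1} and \ref{thm:2} in Section \ref{sec:ex}.
A linear lemma is proved in Appendix \ref{sec:a}.

We use the conventions $(\nabla u)_{ij}=\partial_ju_i$, $(\div F)_i=\sum_j\partial_jF_{ij}$, $(a\otimes b)_{ij}=a_ib_j$ and $a^\perp=(-a_2,a_1)$.
The polar unit vectors are $e_r$ and $e_\theta$, and $\mathbb P$ is the Helmholtz projection.
The space $C_{c,\sigma}^\infty$ consists of the divergence free test fields, and $C_0(\R^2)$ of the continuous functions that vanish at infinity.
The letter $C$ denotes constants that depend only on $\varphi$, unless other arguments are shown.

\section{Preliminaries}\label{sec:pre}
For $v\in D$, let $a(x,r)$ be the mean of $v$ over $\partial B_r(x)$, and let $a(r)=a(0,r)$. Put $\varphi_r=r^{-2}\varphi(\cdot/r)$ and $S_rv=\varphi_r*v$.
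The Cauchy--Schwarz, Poincar\'e--Sobolev and trace inequalities give, for $0<s<r$,
\begin{gather}
|a(x,r)-a(x,s)|\leq C\sqrt{\log(r/s)}\,\|\nabla v\|_{L^2(B_r(x))},\label{e1}\\
|S_rv(x)-a(x,r)|+r^{-1/2}\|v-a(x,r)\|_{L^4(B_{4r}(x))}\leq C\|\nabla v\|_{L^2(B_{4r}(x))},\label{e2}\\
r^{-1}\|v-S_rv\|+r\|\nabla S_rv\|_{L^\infty}+\|S_rv-S_{2r}v\|_{L^\infty}\leq C_1\|\nabla v\|.\label{e3}
\end{gather}
From \eqref{e1} and \eqref{e2} we obtain, for $r\geq1$,
\begin{equation}\label{e4}
\|v-S_rv(x)\|_{L^2(B_1(x))}\leq C\sqrt{\log(2+r)}\,\|\nabla v\|_{L^2(B_{4r}(x))}.
\end{equation}
On $D_\sigma$ we have $\|\nabla v\|=\|\partial_1v_2-\partial_2v_1\|$, and $\Delta C_c^\infty$ is dense in $L^2$. Therefore
\begin{equation}\label{density}
\inf_{z\in C_{c,\sigma}^\infty}\|\nabla(v-z)\|=0\qquad\text{for every }v\in D_\sigma .
\end{equation}
We use Wente's inequality in the following form \cite{Wen,CLMS}.

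\begin{lemm}\label{lemm:wente}
For $v\in D$ there is $P\in C_0(\R^2)$ such that $\Delta P=2\det\nabla v$ and $\|P\|_{L^\infty}+\|\nabla P\|\leq C\|\nabla v\|^2$.
\end{lemm}

The central object of the paper is a field $v\in D_\sigma$ that satisfies, for some distribution $p$,
\begin{equation}\label{Euler}
\begin{gathered}
\div(v\otimes v)+\nabla p=\div H+\gamma\varphi+g\quad\text{in }\R^2,\\
H\in L^2,\qquad \gamma\in\R^2,\qquad g\in L^2,\qquad \div g=0 .
\end{gathered}
\end{equation}
Let $N$ be the Newtonian potential of $\varphi$. Then $\Delta N=\varphi$, $|\nabla N|\leq C(1+|x|)^{-1}$ and $\nabla^2N\in L^2$.

\begin{lemm}\label{lemm:pressure}
Assume \eqref{Euler}. Let $P$ be as in Lemma \ref{lemm:wente}, and set $G=H-(\Delta^{-1}\div\div H)I$. Then $\|G\|\leq C\|H\|$ and
\begin{equation}\label{Euler2}
(v\cdot\nabla)v+\nabla(P+\gamma\cdot\nabla N)=\div G+\gamma\varphi+g .
\end{equation}
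\end{lemm}
\begin{proof}
Let $X$ be the difference of the two sides of \eqref{Euler2}. It is a gradient by \eqref{Euler}. It is divergence free, because $\div((v\cdot\nabla)v)=-2\det\nabla v$ and $\div\div G=0$.
Hence $X$ is harmonic, and $X=S_RX$ for all $R$.
For fixed $x$, the mean of $|v|^2$ over $B_R(x)$ is $O(\log R)$ by \eqref{e1} and \eqref{e2}. Moving the derivatives onto $\varphi_R$, we find $S_RX(x)=O(R^{-1}\log R)$. Thus $X=0$.
\end{proof}

We next record how periodic solutions lead to \eqref{Euler}. For $\ep\geq0$ and $U\in\R^2$, consider
\begin{equation}\label{damped}
\partial_tu+\ep(u-U)-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad\div u=0 .
\end{equation}
Let $u=v+w$ be a solution in the class \eqref{class}, with $v-U\in L^2$ if $\ep>0$.
Averaging in time shows that $v$ satisfies \eqref{Euler} with
\begin{equation}\label{mean}
H=\nabla v+\overline F-\overline{w\otimes w},\qquad\gamma=\overline c,\qquad g=-\ep(v-U).
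\end{equation}
Here Ladyzhenskaya's inequality gives
\begin{equation}\label{reynolds}
\|\overline{w\otimes w}\|\leq C\|w\|_\T\|\nabla w\|_\T .
\end{equation}
If moreover $v\in L^\infty+H^1$, then $v\otimes w$ and $w\otimes w$ lie in $L^2(\T\times\R^2)$, and
\begin{equation}\label{osc}
\begin{gathered}
\partial_tw+\ep w=h-\overline h\quad\text{in }L^2(\T;H^{-1}),\\
h=\mathbb P\left[\div(\nabla w+F-v\otimes w-w\otimes v-w\otimes w)+c\varphi\right].
\end{gathered}
\end{equation}
In that case we may test \eqref{osc} with $w$, which gives
\begin{equation}\label{oscenergy}
\begin{split}
\frac12\frac{d}{dt}\|w\|^2+\ep\|w\|^2+\|\nabla w\|^2
={}&-\int(w\otimes w):\nabla v+(c-\overline c)\cdot\int\varphi w\\
&-\int(F-\overline F+\overline{w\otimes w}):\nabla w .
\end{split}
\end{equation}

\section{Inviscid analysis: The velocity estimate}\label{sec:vel}
The following proposition removes the logarithm from \eqref{e1}.

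\begin{prop}\label{prop:vel}
Let $v\in D_\sigma$, $P\in L^\infty$, $G\in L^2_\loc$ and $g\in L^2$ satisfy
\begin{equation}\label{E3}
(v\cdot\nabla)v+\nabla P=\div G+g\quad\text{in }\R^2 .
\end{equation}
Let $0<r_1<r_2$ and $\mathcal E>0$ be such that
\begin{equation}\label{hyp}
\begin{gathered}
\|\nabla v\|\leq\mathcal E,\qquad\|P\|_{L^\infty}\leq\mathcal E^2,\qquad\|g\|\leq\mathcal E^2(r_1/r_2)^{1/4},\\
\|G\|_{L^2(B_r)}\leq\mathcal E^2r_1^{7/8}r^{1/8}\quad\text{for all }r\geq r_1 .
\end{gathered}
\end{equation}
Then $|a(r_1)-a(r_2)|\leq C\mathcal E$.
\end{prop}

\begin{proof}
\emph{Step 1. Normalization.}
Suppose that $|a(r_1)-a(r_2)|>M\mathcal E$, where $M\geq2$ is a large number to be fixed. The constants below do not depend on $M$.
One of the vectors $a(r_1)$, $a(r_2)$, say $b$, satisfies $|b|\geq M\mathcal E/2$. Put $\rho=M\mathcal E/200\leq|b|/100$.
We follow the continuous curve $a(r)$ from this endpoint until its distance from $b$ first equals $\rho$. This gives an interval $[s_1,s_2]\subset[r_1,r_2]$ on which $|a-b|\leq\rho$, with $|a(s_1)-a(s_2)|=\rho$.

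The hypotheses \eqref{hyp} remain true with $s_1,s_2$ in place of $r_1,r_2$. We rotate the coordinates and replace $v$, $P$, $G$, $g$ by
\[
|b|^{-1}v(s_1\cdot),\quad |b|^{-2}P(s_1\cdot),\quad |b|^{-2}G(s_1\cdot),\quad |b|^{-2}s_1g(s_1\cdot).
\]
This preserves \eqref{E3}. With $R=s_2/s_1$ and $\delta=\mathcal E/|b|\leq2/M$, we now have
\begin{equation}\label{norm}
\begin{gathered}
|a(r)-e_1|\leq\tfrac1{100}\quad(1\leq r\leq R),\qquad\|\nabla v\|\leq\delta,\qquad\|P\|_{L^\infty}\leq\delta^2,\\
\|G\|_{L^2(B_r)}\leq\delta^2r^{1/8}\quad(r\geq1),\qquad\|g\|\leq\delta^2R^{-1/4}.
\end{gathered}
\end{equation}
We shall prove that
\begin{equation}\label{goal}
|a(1)-a(R)|\leq C\delta .
\end{equation}
This means $\rho\leq C\mathcal E$, which is a contradiction for large $M$.
By \eqref{e1} we may assume $R\geq16$. From \eqref{e2},
\begin{equation}\label{L4}
\|v-a(r)\|_{L^4(B_{4r})}\leq C\delta r^{1/2},\qquad\|v\|_{L^4(B_{4r})}\leq Cr^{1/2}\qquad(1\leq r\leq R).
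\end{equation}

Let $\omega=\partial_1v_2-\partial_2v_1$ and $\Phi=P+\frac12|v|^2$. Since $(v\cdot\nabla)v=\frac12\nabla|v|^2+\omega v^\perp$, every compactly supported $\zeta\in H^1$ satisfies
\begin{equation}\label{Lamb}
\int\Phi\div\zeta=\int\omega\,v^\perp\cdot\zeta+\int G:\nabla\zeta-\int g\cdot\zeta .
\end{equation}
Fix a smooth function $\chi(r)$ that is supported in $[1,R]$, equals $1$ on $[2,R/2]$, and satisfies $0\leq\chi\leq1$ and $|\chi'|\leq C/r$.
For integers $j\geq0$ with $2^j<R$, put
\[
A_j=\{x\ ;\ 2^j<|x|<\min(2^{j+1},R)\}.
\]

\emph{Step 2. The stream tube.}
Write $v=(\partial_2\psi,-\partial_1\psi)$ with $\psi(0)=0$. Morrey's inequality and \eqref{L4} give
\[
|\psi(x)-a_1(r)x_2+a_2(r)x_1|\leq C\delta r\qquad(|x|=r\in[1,R]).
\]
Hence, if $M$ is large,
\begin{equation}\label{psi}
|\psi(x)-x_2|\leq|x|/50\qquad(1\leq|x|\leq R).
\end{equation}
For $1\leq r\leq R$ define
\[
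\kappa(r)=r^{-1/4}+(r/R)^{1/4},\qquad m(r)=r\kappa(r)/10 .
\]
Then $r^{3/4}/10\leq m\leq r/5$ and $r|m'|+r^2|m''|\leq Cm$. On $[1,2]$ and on $[R/2,R]$ we have $m\geq r/20$.

Let $\eta$ be a smooth function that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. On the right half $\{x_1>0\}$ of the annulus $\{1<|x|<R\}$, set
\[
k=\eta\left(\frac{\psi(x)}{m(|x|)}\right),\qquad
Z=(\partial_2k,-\partial_1k)=\frac1m\,\eta'\left(\frac\psi m\right)\left(v+\frac{\psi m'}{m}e_\theta\right).
\]
By \eqref{psi}, $k=1$ where $x_2\geq|x|/4$ and $k=0$ where $x_2\leq-|x|/4$.
We may therefore extend $Z$ by zero to a divergence free $H^1$ field on the whole annulus. It is supported in $\Sigma=\{|\psi|\leq m\}$. Since $Z\cdot e_r=r^{-1}\partial_\theta k$,
\begin{equation}\label{flux}
\int_{\partial B_r}Z\cdot e_r\,ds=1\qquad\text{for a.e. }r\in(1,R).
\end{equation}
The formula for $Z$ also gives
\begin{equation}\label{Z}
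|v^\perp\cdot Z|\leq C\frac{|v|}{|x|}1_\Sigma,\qquad
|Z|\leq C\frac{1+|v|}{m},\qquad
|\nabla Z|\leq C\left(\frac{|\nabla v|}{m}+\frac{1+|v|^2}{m^2}\right).
\end{equation}

We claim that, with $r=2^j$,
\begin{equation}\label{tube}
\int_{\Sigma\cap A_j}|v|^2\leq C\kappa(r)r^2 .
\end{equation}
Put $m_0=m(r)$, so that $|\psi|\leq4m_0$ on $\Sigma\cap A_j$.
Let $\beta$ be a smooth, bounded, nondecreasing function with bounded derivative and with $\beta'\geq1$ on $[-4,4]$. Let $0\leq\vartheta\leq1$ be supported in $B_{4r}$, equal to $1$ on $B_{2r}$, and such that $|\nabla\vartheta|\leq C/r$.
Integrating by parts and using \eqref{L4}, we get
\[
\frac1{m_0}\int\vartheta\,\beta'\left(\frac{\psi}{m_0}\right)|\nabla\psi|^2
=-\int\beta\left(\frac\psi{m_0}\right)(\nabla\vartheta\cdot\nabla\psi+\vartheta\Delta\psi)\leq Cr .
\]
This proves \eqref{tube}.

\emph{Step 3. The speed.}
We take $\zeta=\chi Z$ in \eqref{Lamb}. Then $\div\zeta=\chi'Z\cdot e_r$.
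By \eqref{flux}, this function has integral $1$ over $\{1<|x|<2\}$ and integral $-1$ over $\{R/2<|x|<R\}$. It vanishes elsewhere, and on these two annuli it is bounded by $C|v|/|x|^2$.
On them we use, with $r=1$ and $r=R$ respectively,
\[
\left|\Phi-\tfrac12|a(r)|^2\right|\leq\delta^2+|v-a(r)|\,(|v|+|a(r)|).
\]
Together with \eqref{L4}, this yields
\[
\int\Phi\div\zeta=\tfrac12|a(1)|^2-\tfrac12|a(R)|^2+O(\delta).
\]

We turn to the right-hand side of \eqref{Lamb}. By \eqref{Z} and \eqref{tube},
\[
\left|\int\omega\,v^\perp\cdot\zeta\right|\leq C\delta\sum_j\kappa(2^j)^{1/2}
\leq C\delta\sum_j\left(2^{-j/8}+(2^j/R)^{1/8}\right)\leq C\delta .
\]
By \eqref{Z}, \eqref{L4} and $m\geq r^{3/4}/10$,
\[
\|\zeta\|_{L^2(A_j)}\leq C2^{j/4},\qquad\|\nabla\zeta\|_{L^2(A_j)}\leq C2^{-j/2}.
\]
Hence \eqref{norm} gives
\[
\left|\int G:\nabla\zeta\right|+\left|\int g\cdot\zeta\right|
\leq C\delta^2\sum_j2^{j/8-j/2}+C\delta^2R^{-1/4}R^{1/4}\leq C\delta^2 .
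\]
We conclude that
\begin{equation}\label{speed}
\left||a(1)|^2-|a(R)|^2\right|\leq C\delta .
\end{equation}

\emph{Step 4. The direction.}
As $\div v=0$, we have $\partial_rv-r^{-1}\partial_\theta v^\perp=\omega e_\theta$. Averaging over circles gives
\[
a'(r)=\frac1{2\pi}\int_0^{2\pi}\omega\,e_\theta\,d\theta,\qquad
a(r)\cdot\frac1{2\pi}\int_0^{2\pi}\omega\,e_r\,d\theta=a_1a_2'-a_2a_1' .
\]
We now take in \eqref{Lamb} the field
\[
\zeta=\frac{\chi(r)}{r\,a_1(r)^2}\,e_\theta ,\qquad r=|x| .
\]
It is divergence free, and it belongs to $H^1$ because $2\pi\int|a'|^2r\,dr\leq\delta^2$. Since $v^\perp\cdot e_\theta=v\cdot e_r$,
\[
\int\omega\,v^\perp\cdot\zeta
=2\pi\int_1^R\chi\left(\frac{a_2}{a_1}\right)'dr+\int\frac{\chi}{a_1^2}\,\omega\,\frac{(v-a(|x|))\cdot e_r}{|x|}\,dx .
\]
The last integral is $O(\delta^2)$ by Wirtinger's inequality on circles.
Furthermore,
\[
\|\nabla\zeta\|_{L^2(A_j)}\leq C2^{-j},\qquad \|\zeta\|\leq C\sqrt{\log R},
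\]
so the terms of \eqref{Lamb} containing $G$ and $g$ are $O(\delta^2)$.
We integrate by parts in the first integral and apply \eqref{e1} on $[1,2]$ and $[R/2,R]$. The result is
\begin{equation}\label{direction}
\left|\frac{a_2(1)}{a_1(1)}-\frac{a_2(R)}{a_1(R)}\right|\leq C\delta .
\end{equation}
The map $a\mapsto(|a|^2,a_2/a_1)$ is bi-Lipschitz on the disc $\{|a-e_1|\leq1/100\}$. Thus \eqref{speed} and \eqref{direction} imply \eqref{goal}.
\end{proof}

\begin{cor}\label{cor:vel}
Let $v\in D_\sigma$ satisfy \eqref{Euler}. Then, for $1\leq r_1<r_2$,
\begin{equation}\label{main}
\|S_{r_1}v-S_{r_2}v\|_{L^\infty}^2
\leq C\left(\|\nabla v\|^2+\frac{\|H\|}{r_1}+\frac{|\gamma|}{\sqrt{r_1}}+\Big(\frac{r_2}{r_1}\Big)^{1/4}\|g\|\right).
\end{equation}
\end{cor}
\begin{proof}
By Lemma \ref{lemm:pressure}, $v$ satisfies \eqref{E3} with $\|P\|_{L^\infty}\leq C\|\nabla v\|^2$ and with the stress
\[
\widetilde G=G+\gamma\otimes\nabla N-(\gamma\cdot\nabla N)I .
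\]
For every $x\in\R^2$ and $r\geq1$ we have $\|\widetilde G\|_{L^2(B_r(x))}\leq C\|H\|+C|\gamma|r^{1/8}$.
Hence \eqref{hyp} holds for circles centered at $x$ whenever $\mathcal E^2$ exceeds the right-hand side of \eqref{main}, taken with a suitable $C$.
Proposition \ref{prop:vel} and \eqref{e2} give the claim.
\end{proof}

\section{Behavior at infinity: Proof of Theorem \ref{thm:3}}\label{sec:inf}
\subsection{Existence of the limit}
Suppose that $v$ satisfies \eqref{Euler} and that $z\in C^\infty_{c,\sigma}$. Then $v-z$ also satisfies \eqref{Euler}, with the same $\gamma$ and $g$ and with the stress
\begin{equation}\label{Hz}
H_z=H-v\otimes z-z\otimes v+z\otimes z\in L^2 .
\end{equation}
This stress may be large, but it enters \eqref{main} only with the factor $1/r_1$.

\begin{prop}\label{prop:limit}
Let $v\in D_\sigma$ satisfy \eqref{Euler} with $g=0$. Then there is $v_\infty\in\R^2$ such that
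\[
\lim_{r\to\infty}\|S_rv-v_\infty\|_{L^\infty}=0,\qquad\lim_{|x|\to\infty}\|v-v_\infty\|_{L^2(B_1(x))}=0 .
\]
In particular, $v\in L^\infty+H^1$.
\end{prop}
\begin{proof}
We apply \eqref{main} to $v-z$. Since $\|S_rz\|_{L^\infty}\to0$ as $r\to\infty$, we obtain
\[
\limsup_{r_1\to\infty}\ \sup_{r_2>r_1}\|S_{r_1}v-S_{r_2}v\|_{L^\infty}\leq C\|\nabla(v-z)\| .
\]
By \eqref{density}, the left-hand side is zero. Thus $S_rv$ converges uniformly, and its limit is a constant $v_\infty$ by \eqref{e3}.
For fixed $r$, the right-hand side of \eqref{e4} tends to zero as $|x|\to\infty$. Hence
\[
\limsup_{|x|\to\infty}\|v-v_\infty\|_{L^2(B_1(x))}\leq C\|S_rv-v_\infty\|_{L^\infty},
\]
and we let $r\to\infty$. Finally, $v-S_rv\in H^1$ by \eqref{e3}.
\end{proof}

\subsection{Absence of energy flux at infinity}
\begin{prop}\label{prop:energy}
In the setting of Proposition \ref{prop:limit}, assume $v_\infty\neq0$. Then
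\begin{equation}\label{noflux}
\int H:\nabla v=\gamma\cdot\int\varphi\,(v-v_\infty).
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1. Reduction to a nearly uniform flow.}
Choose $r$ so large that $\widetilde v=S_rv$ satisfies $\|\widetilde v-v_\infty\|_{L^\infty}\leq|v_\infty|/2$. Put $z=v-\widetilde v\in H^1$.
Then $\widetilde v$ satisfies \eqref{Euler} with the stress
\[
\widetilde H=H-\widetilde v\otimes z-z\otimes v\in L^2 .
\]
Since $(v\cdot\nabla)v\in L^2+L^{4/3}$, we may test the equation for $v$ with $z$. Using $\int((v\cdot\nabla)z)\cdot z=0$, we get
\[
\int H:\nabla z-\gamma\cdot\int\varphi z=-\int((v\cdot\nabla)\widetilde v)\cdot z .
\]
Also $\int z\cdot\nabla|\widetilde v|^2=0$, because $z\in L^2$ is divergence free and $\nabla|\widetilde v|^2\in L^2$. Therefore
\[
\int(H-\widetilde H):\nabla\widetilde v=\int((v\cdot\nabla)\widetilde v)\cdot z .
\]
Adding these identities shows that \eqref{noflux} for $(v,H)$ is equivalent to \eqref{noflux} for $(\widetilde v,\widetilde H)$.
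After a rotation and a division by $|v_\infty|$, we may thus assume that $v$ is smooth and
\[
|v-e_1|\leq\tfrac12,\qquad v-e_1\in C_0(\R^2).
\]
Let $G$ be as in Lemma \ref{lemm:pressure}, and set
\[
\Pi=P+\gamma\cdot\nabla N,\qquad\Phi=\Pi+\tfrac12(|v|^2-1).
\]
Then $\Phi\in C_0(\R^2)$, $\nabla\Phi\in L^2$, and $G:\nabla v=H:\nabla v$.

\emph{Step 2. The Bernoulli function.}
Multiplying \eqref{Euler2} by $v$ gives
\begin{equation}\label{bern}
\div(\Phi v)=\div(G^{\top}v)-b,\qquad b=G:\nabla v-\varphi\,\gamma\cdot v\in L^1 .
\end{equation}
Write $v=(\partial_2\psi,-\partial_1\psi)$. The map $\Xi(x)=(x_1,\psi(x))$ is a smooth bi-Lipschitz diffeomorphism of $\R^2$, with Jacobian $v_1\in[\frac12,\frac32]$.
For a test function $\phi$ we have $v\cdot\nabla(\phi\circ\Xi)=v_1\,(\partial_1\phi)\circ\Xi$.
Testing \eqref{bern} with $\phi\circ\Xi$, we find that $\Phi^*=\Phi\circ\Xi^{-1}$ satisfies
\[
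\partial_1\Phi^*=\div B-b^*\qquad\text{with some }B\in L^2,\ b^*\in L^1 .
\]
Since $\Phi^*\in C_0(\R^2)$ and $\nabla\Phi^*\in L^2$, Lemma \ref{lemm:lin} applies. It shows that $\int\Phi(x_1,x_2)^2\,dx_2$ is bounded and tends to zero as $|x_1|\to\infty$.
With the weight $\varrho_R=(R+|x|)^{-3/2}$, it follows that
\begin{equation}\label{Phi}
\int\Phi^2\varrho_R\,dx=o(R^{-1/2})\qquad(R\to\infty).
\end{equation}

\emph{Step 3. The velocity.}
Put
\[
\alpha=\tfrac12(v_1^2-v_2^2-1),\qquad\beta=v_1v_2,\qquad Y=G+\gamma\otimes\nabla N-\Phi I .
\]
The equation \eqref{Euler2} can be written as
\[
(\partial_1\alpha+\partial_2\beta,\ \partial_1\beta-\partial_2\alpha)=\div Y .
\]
Hence $\Delta\alpha$ and $\Delta\beta$ are linear combinations of second derivatives of the entries of $Y$. By \eqref{Phi}, $G\in L^2$ and the decay of $\nabla N$, we have $\int|Y|^2\varrho_R=o(R^{-1/2})$.

The weights $\varrho_R$ are, up to constant factors, dilates of one Muckenhoupt $A_2$ weight. So the Riesz transforms are bounded on $L^2(\varrho_R\,dx)$, uniformly in $R$ \cite[Chapter V]{Ste}.
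It follows that $\alpha$ and $\beta$ are linear combinations of double Riesz transforms of the entries of $Y$, up to harmonic functions.
These harmonic functions are zero. Indeed, the means over $B_s(x)$ of a function in $C_0(\R^2)+L^2(\varrho_1\,dx)$ tend to zero as $s\to\infty$.
Consequently $\int(\alpha^2+\beta^2)\varrho_R=o(R^{-1/2})$.

Let $y=v-e_1$. In complex notation, $2(\alpha+i\beta)=(v-1)(v+1)$. Thus $|y|\leq C(|\alpha|+|\beta|)$. Since also $|\Pi|\leq|\Phi|+C|y|$, we obtain
\begin{equation}\label{small}
\int_{B_{2R}}(|y|^2+\Pi^2)\,dx=o(R).
\end{equation}

\emph{Step 4. Conclusion.}
Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Testing \eqref{Euler2} with $\chi_Ry$ gives
\[
\int\chi_R\,(G:\nabla v-\varphi\,\gamma\cdot y)=\int\left(\tfrac12|y|^2v+\Pi y-G^{\top}y\right)\cdot\nabla\chi_R .
\]
The right-hand side tends to zero by \eqref{small} and $G\in L^2$. This proves \eqref{noflux}.
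\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
Let $u=v+w$ be a $T$-periodic solution. By \eqref{mean} with $\ep=0$, Proposition \ref{prop:limit} applies to $v$. Put $u_\infty=v_\infty$.
The set $\{w(t)\ ;\ t\in\T\}$ is compact in $L^2$, so $\sup_t\|w(t)\|_{L^2(B_1(x))}\to0$ as $|x|\to\infty$. Hence $u$ has the limit $u_\infty$.

If $u_\infty\neq0$, Proposition \ref{prop:energy} gives
\[
\|\nabla v\|^2=\int\overline{w\otimes w}:\nabla v+\langle f,v-u_\infty\rangle .
\]
Since $v\in L^\infty+H^1$, the identity \eqref{oscenergy} holds. Its time average is
\[
\|\nabla w\|_\T^2=-\int\overline{w\otimes w}:\nabla v+\langle f,w\rangle .
\]
The sum of the two identities is \eqref{energy}. \qed

\section{Construction of solutions: Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:ex}
Fix $U\in\R^2$. If $K_0=0$ we take $u=U$, so we assume $K_0>0$. Throughout this section,
\[
0<\ep\leq\min\{1,\,K_0^4,\,(4T)^{-1}\}.
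\]

\subsection{The damped problem}
The system \eqref{damped} has a solution $u$ such that $y=u-U$ lies in $C(\T;L^2)\cap L^2(\T;H^1)$ and
\begin{equation}\label{dampedenergy}
\|\nabla u\|_\T^2+\ep\|u-U\|_\T^2=\langle f,u-U\rangle .
\end{equation}
We recall the standard argument. The Galerkin approximations of $y$, with a basis in $C^\infty_{c,\sigma}$, satisfy
\[
\frac{d}{dt}\|y\|^2+\ep\|y\|_{H^1}^2\leq\ep^{-1}\|f\|_{H^{-1}}^2 .
\]
Hence the period map sends a ball into itself, and the radius does not depend on the dimension. Brouwer's theorem gives periodic approximations.
One passes to the limit as for the initial value problem \cite[Chapter III]{Tem}.
In two dimensions the limit satisfies $\partial_ty\in L^2(\T;H^{-1})$, which yields continuity in time and \eqref{dampedenergy}.
If $f$ is independent of time, the stationary Galerkin method gives a stationary solution, and we choose that one.

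\begin{prop}\label{prop:bounds}
The solution $u=v+w$ of the damped problem satisfies
\begin{equation}\label{bound}
\begin{split}
\|\nabla u\|_\T+\sqrt\ep\,\|u-U\|_\T+\sup_x\|u-U\|_{L^2(\T\times B_1(x))}\qquad&\\
\leq C(T,U)K_0\log(2+K_0+K_0^{-1}).&
\end{split}
\end{equation}
Moreover, $w$ is bounded in $L^\infty(\T;L^2)$ and $\partial_tw$ is bounded in $L^2(\T;H^{-1})$, uniformly in $\ep$.
\end{prop}

\begin{proof}
Put
\[
K=K_0+\|\nabla u\|_\T+\sqrt\ep\,\|u-U\|_\T,\qquad W=\|w\|_\T .
\]

\emph{Step 1. The mean flow controls the oscillation.}
Let $\sigma>0$. We apply $S_\sigma$ to \eqref{osc} and split $v=S_\sigma v+(v-S_\sigma v)$. The operator $\nabla S_\sigma$ has norm at most $C/\sigma$ on $L^2$, and at most $C/\sigma^2$ from $L^1$ to $L^2$. Also $\|S_\sigma\varphi\|\leq C/\sigma$. With \eqref{e3} and Ladyzhenskaya's inequality, we get
\[
\|S_\sigma h\|\leq\frac C\sigma\Big(\|\nabla w\|+\|F\|+|c|+\big(\|S_\sigma v\|_{L^\infty}+\|\nabla v\|+\|\nabla w\|\big)\|w\|\Big)
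\]
for a.e.\ $t$. As $S_\sigma w$ has zero time average,
\[
\sup_t\|S_\sigma w\|\leq\int_0^T\|\partial_tS_\sigma w\|\,dt
\leq\frac{CT}{\sigma}\Big(K+\big(\|S_\sigma v\|_{L^\infty}+K\big)W\Big)+\ep TW .
\]
We also have $\|w-S_\sigma w\|_\T\leq C\sigma K$ and $\ep T\leq1/4$. Thus there is $C_2$ such that
\begin{equation}\label{cond}
\sigma\geq\sqrt T,\qquad\sigma\geq C_2T\big(\|S_\sigma v\|_{L^\infty}+K\big)
\end{equation}
imply
\begin{equation}\label{W}
W\leq C\sigma K .
\end{equation}

\emph{Step 2. The oscillation controls the mean flow.}
Assume \eqref{cond} and $\sigma\geq1+K_0^{-2}$. By \eqref{mean}, \eqref{reynolds} and \eqref{W},
\[
\|H\|\leq CK+C\sigma K^2,\qquad|\gamma|\leq K,\qquad\|g\|\leq\sqrt\ep\,K .
\]
We apply \eqref{main} with $r_1=\sigma$ and $r_2=\max\{2\sigma,1/\ep\}$. Since $\sigma^{-1/2}\leq K_0$ and $\ep^{1/4}\leq K_0$,
\[
\|S_\sigma v-S_{r_2}v\|_{L^\infty}^2\leq C\big(K^2+\sigma^{-1/2}K+\ep^{1/4}K\big)\leq CK^2 .
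\]
On the other hand,
\begin{equation}\label{far}
\|S_{r}v-U\|_{L^\infty}\leq Cr^{-1}\|v-U\|\leq C\sqrt\ep\,K\qquad(r\geq1/\ep).
\end{equation}
Hence
\begin{equation}\label{coarse}
\|S_\sigma v-U\|_{L^\infty}\leq C_3K .
\end{equation}

\emph{Step 3. Induction on the scale.}
With $C_1$ from \eqref{e3}, set
\[
\sigma_0=1+\sqrt T+K_0^{-2}+C_2(C_1+C_3+1)T(|U|+K).
\]
Since $v-U\in L^2$, the bound \eqref{coarse} holds at $\sigma=2^n\sigma_0$ for all large $n$.
Suppose that it holds at $2\sigma$, where $\sigma\geq\sigma_0$. Then $\|S_\sigma v\|_{L^\infty}\leq|U|+(C_1+C_3)K$ by \eqref{e3}, so \eqref{cond} holds at $\sigma$. By Steps 1 and 2, both \eqref{W} and \eqref{coarse} hold at $\sigma$.
By downward induction, they hold at $\sigma=\sigma_0$.

\emph{Step 4. Closing the estimate.}
Put $L=\sqrt{\log(2+\sigma_0)}\geq1$. We use \eqref{e4} with $r=\sigma_0$ at a.e.\ time, together with \eqref{coarse}, \eqref{W} and $\|S_{\sigma_0}w(t)\|_{L^\infty}\leq C\|w(t)\|/\sigma_0$. This gives
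\begin{equation}\label{uloc}
\sup_x\|u-U\|_{L^2(\T\times B_1(x))}\leq CKL .
\end{equation}
Therefore $\langle f,u-U\rangle\leq CK_0KL$, and \eqref{dampedenergy} yields $K\leq CK_0L$.
Since $L\leq C\sigma_0^{1/2}$, we find
\[
K\leq C(T,U)\big(1+K_0+K_0K^{1/2}\big).
\]
Hence $K\leq C(T,U)(1+K_0^2)$, and so $L^2\leq C(T,U)\log(2+K_0+K_0^{-1})$.
Now \eqref{bound} follows from $K\leq CK_0L$ and \eqref{uloc}.

In particular, $K$, $\sigma_0$ and $W$ are bounded uniformly in $\ep$. The right-hand side of \eqref{oscenergy} is then bounded in $L^1(\T)$, so $w$ is bounded in $L^\infty(\T;L^2)$.
By \eqref{coarse} and \eqref{e3}, $v$ is bounded in $L^\infty+H^1$. The bound for $\partial_tw$ now follows from \eqref{osc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
Denote the damped solutions by $u^\ep=v^\ep+w^\ep$.
By Proposition \ref{prop:bounds} and the Rellich and Aubin--Lions lemmas, there is a sequence $\ep\to0$ along which
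\[
u^\ep\to u\ \text{ in }L^2_\loc(\T\times\R^2),\qquad\nabla u^\ep\rightharpoonup\nabla u\ \text{ in }L^2(\T\times\R^2).
\]
Also $\ep(u^\ep-U)\to0$ in $L^2$.
The limit $u=v+w$ solves \eqref{NS} and inherits the bounds of Proposition \ref{prop:bounds}. In particular $w\in C(\T;L^2)$, and $u$ is a $T$-periodic solution. It is stationary if $f$ is.
By Theorem \ref{thm:3}, it has a limit $u_\infty$.

Put $d=\limsup_{\ep\to0}\|\nabla(u^\ep-u)\|_\T$. By weak convergence and \eqref{dampedenergy},
\begin{equation}\label{d}
d^2=\limsup_{\ep\to0}\|\nabla u^\ep\|_\T^2-\|\nabla u\|_\T^2\leq\langle f,u-U\rangle-\|\nabla u\|_\T^2 .
\end{equation}
Fix $z\in C^\infty_{c,\sigma}$. The fields $v^\ep-z$ satisfy \eqref{Euler} with $\gamma=\overline c$, with $\|g\|=O(\sqrt\ep)$, and with stresses \eqref{Hz} that are bounded in $L^2$ uniformly in $\ep$.
We apply \eqref{main} to them at the point $0$, with $r_1=r\geq1$ fixed and $r_2=1/\ep$.
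The term containing $g$ is $O(\ep^{1/4})$, and $S_{1/\ep}(v^\ep-z)(0)\to U$ by \eqref{far}. Letting $\ep\to0$, we obtain
\[
|S_r(v-z)(0)-U|^2\leq C\big(d+\|\nabla(v-z)\|\big)^2+C(z,f,T,U)\,r^{-1/2}.
\]
We let $r\to\infty$ and use Proposition \ref{prop:limit}. Then we take the infimum over $z$ and use \eqref{density}. The result is $|u_\infty-U|^2\leq C_0d^2$. Together with \eqref{d}, this proves \eqref{defect}.

If $u_\infty\neq0$, the energy equality \eqref{energy} gives
\[
\langle f,u-U\rangle-\|\nabla u\|_\T^2=\langle f,u_\infty-U\rangle=\overline c\cdot(u_\infty-U).
\]
This proves (1). If $c=0$, the right-hand side of \eqref{defect} is at most
\[
C_0\big(\|F\|_\T\|\nabla u\|_\T-\|\nabla u\|_\T^2\big)\leq C_0\|F\|_\T^2/4 .
\]
Under the hypothesis of (2) we therefore have $u_\infty\neq0$, and (1) gives $u_\infty=U$. \qed

\subsection{Proof of Theorem \ref{thm:1}}
We take the solution just constructed with $U=0$. By Theorem \ref{thm:2}\,(1), the inequality $|u_\infty|^2\leq C_0\,\overline c\cdot u_\infty$ holds if $u_\infty\neq0$, and it is trivial if $u_\infty=0$. This proves (2), and (1) is the case $c=0$. The estimate \eqref{apriori} follows from \eqref{bound} by weak lower semicontinuity. \qed

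\appendix
\section{A lemma on the scalar Oseen equation}\label{sec:a}
\begin{lemm}\label{lemm:lin}
Let $\Phi\in C_0(\R^2)$ satisfy $\nabla\Phi\in L^2$ and $\partial_1\Phi=\div B-b$, where $B\in L^2$ and $b\in L^1$.
Then $\|\Phi(x_1,\cdot)\|_{L^2(\R)}$ is bounded and tends to zero as $|x_1|\to\infty$, outside a null set of values of $x_1$.
\end{lemm}
\begin{proof}
We have $(\partial_1-\Delta)\Phi=\div B'-b$ with $B'=B-\nabla\Phi\in L^2$. Define $\Phi_1$ by
\[
\widehat{\Phi_1}(\xi)=\frac{i\xi\cdot\widehat{B'}(\xi)}{i\xi_1+|\xi|^2}.
\]
For $\xi_2\neq0$,
\[
\int_\R\frac{|\xi|^2}{\xi_1^2+|\xi|^4}\,d\xi_1\leq\int_\R\left(\frac1{1+\xi_1^2}+\frac{\xi_2^2}{\xi_1^2+\xi_2^4}\right)d\xi_1=2\pi .
\]
Hence $\widehat{\Phi_1}\in L^2_{\xi_2}L^1_{\xi_1}$. By the Riemann--Lebesgue lemma and dominated convergence, $\Phi_1$ has the asserted property.

Next let $E$ be the fundamental solution of $\partial_1-\Delta$ whose Fourier transform in $x_2$ is
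\[
\frac1{2\lambda}\,e^{x_1/2-\lambda|x_1|},\qquad\lambda=\sqrt{\tfrac14+\xi_2^2}.
\]
This expression is bounded by $1/(2\lambda)\in L^2(\R)$, and it tends to zero as $|x_1|\to\infty$ if $\xi_2\neq0$. So $E$ has the asserted property. By Minkowski's inequality and dominated convergence, so does $\Phi_2=-E*b$.

The difference $\Phi-\Phi_1-\Phi_2$ is a tempered solution of the homogeneous equation. The symbol $i\xi_1+|\xi|^2$ vanishes only at the origin, so this difference is a polynomial. It belongs to $C_0(\R^2)+L^\infty_{x_1}L^2_{x_2}$, and is therefore zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ami} C.~J. Amick, \emph{On Leray's problem of steady Navier--Stokes flow past a body in the plane}, Acta Math. \textbf{161} (1988), 71--130.
\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.
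\bibitem{Fuj-st} M. Fujii, \emph{Ill-posedness of the two-dimensional stationary Navier--Stokes equations on the whole plane}, arXiv:2304.08367.
\bibitem{Fuj} M. Fujii, \emph{Time-periodic solutions to the Navier--Stokes equations on the whole space including the two-dimensional case}, arXiv:2312.10878.
\bibitem{Fuj-Tsu} M. Fujii and H. Tsurumi, \emph{Well-posedness of the two-dimensional stationary Navier--Stokes equations around a uniform flow}, arXiv:2407.05012.
\bibitem{Gal-book} G.~P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations. Steady-state problems}, 2nd ed., Springer, 2011.
\bibitem{Gal-13} G.~P. Galdi, \emph{Existence and uniqueness of time-periodic solutions to the Navier--Stokes equations in the whole plane}, Discrete Contin. Dyn. Syst. Ser. S \textbf{6} (2013), 1237--1257.
\bibitem{Gal-Kye} G.~P. Galdi and M. Kyed, \emph{Time-periodic solutions to the Navier--Stokes equations}, in: Handbook of Mathematical Analysis in Mechanics of Viscous Fluids, Springer, 2018.
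\bibitem{Gal-Sil} G.~P. Galdi and A.~L. Silvestre, \emph{Existence of time-periodic solutions to the Navier--Stokes equations around a moving body}, Pacific J. Math. \textbf{223} (2006), 251--267.
\bibitem{Gil-Wei} D. Gilbarg and H.~F. Weinberger, \emph{Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{5} (1978), 381--404.
\bibitem{GKR} J. Guillod, M. Korobkov and X. Ren, \emph{Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force}, Comm. Math. Phys. \textbf{397} (2023); arXiv:2111.11042.
\bibitem{Gui-Wit} J. Guillod and P. Wittwer, \emph{Existence and uniqueness of steady weak solutions to the Navier--Stokes equations in $\R^2$}, Proc. Amer. Math. Soc. \textbf{146} (2018); arXiv:1703.06465.
\bibitem{HMN} M. Higaki, Y. Maekawa and Y. Nakahara, \emph{On the two-dimensional steady Navier--Stokes equations related to flows around a rotating obstacle}, RIMS K\^oky\^uroku Bessatsu \textbf{B67} (2017), 107--122.
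\bibitem{KPR} M. Korobkov, K. Pileckas and R. Russo, \emph{On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains}, Arch. Ration. Mech. Anal. \textbf{233} (2019), 385--407.
\bibitem{Kor-Zhu} M. Korobkov and Z. Zhuang, \emph{Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity}, arXiv:2609.30844.
\bibitem{Koz-Nak} H. Kozono and M. Nakao, \emph{Periodic solutions of the Navier--Stokes equations in unbounded domains}, Tohoku Math. J. \textbf{48} (1996), 33--50.
\bibitem{Ler} J. Leray, \emph{\'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique}, J. Math. Pures Appl. \textbf{12} (1933), 1--82.
\bibitem{Mar} P. Maremonti, \emph{Existence and stability of time-periodic solutions to the Navier--Stokes equations in the whole space}, Nonlinearity \textbf{4} (1991), 503--529.
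\bibitem{Ste} E.~M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.
\bibitem{Tem} R. Temam, \emph{Navier--Stokes equations}, 3rd ed., North-Holland, 1984.
\bibitem{Wen} H.~C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. \textbf{26} (1969), 318--344.
\bibitem{Yam-00} M. Yamazaki, \emph{The Navier--Stokes equations in the weak-$L^n$ space with time-dependent external force}, Math. Ann. \textbf{317} (2000), 635--675.
\bibitem{Yam-09} M. Yamazaki, \emph{The stationary Navier--Stokes equation on the whole plane with external force with antisymmetry}, Ann. Univ. Ferrara \textbf{55} (2009), 407--423.
\end{thebibliography}

\end{document}
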